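\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\Map}{\mathrm{Map}}
\newcommand{\Rat}{\mathrm{Rat}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\Oo}{\mathcal{O}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\db}{\bar\partial}

\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{defn}{Definition}[section]

\begin{document}

\title{Minimax Dirichlet energies of torsion classes in spaces of maps of the two-sphere}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The width of a homology class in the space of degree-$d$ maps $S^2\to S^2$ is the lowest level of the Dirichlet energy at which the class can be represented. The width of the class which detects the first $p$-torsion in the homotopy groups of $S^2$ is determined for every odd prime $p$ and every degree $d\ge0$. It equals $4\pi(p-1+d)$ for $d\le(p+1)/2$, $4\pi(2p-d)$ for $(p+1)/2\le d\le p$, and $4\pi d$ for $d\ge p$. The width of every nonzero class is shown to lie between two explicit linear functions of its dimension. The maps of energy less than $4\pi(d+2)$ are shown to deformation retract onto the rational maps, and this threshold is sharp.
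\end{abstract}

\section{Introduction}

Let $S^2$ be the unit sphere, and let $\Map_d$ denote the space of maps $u:S^2\to S^2$ of degree $d$. Reflection of the target identifies $\Map_{-d}$ with $\Map_d$, so results will be stated for $d\ge0$. On $\Map_d$ the Dirichlet energy
\[
E(u)=\frac12\int_{S^2}|du|^2
\]
has minimum $4\pi d$, attained on the space $\Rat_d$ of rational maps. A class $\alpha\in H_n(\Map_d)$, with coefficients in a field, is said to be {\it carried} by a subset if it lies in the image of the homology of that subset. Its {\it width} is the minimax value
\[
w(\alpha)=\inf\bigl\{c:\ \alpha\text{ is carried by }\{E<c\}\bigr\}.
\]
The rational homology of $\Map_d$ stops in dimension three, so that all the higher classes are torsion phenomena. For an odd prime $p$ the basic one is the class $y_{p,d}\in H_{2p-2}(\Map_d;\F_p)$ which comes from the first $p$-torsion in $\pi_*(S^2)$, namely that in $\pi_{2p}(S^2)$.

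Our main result (Theorem~\ref{thm:main}) is that
\begin{equation}\label{eq:main}
\frac{w(y_{p,d})}{4\pi}=
\begin{cases}
p-1+d,&0\le d\le (p+1)/2,\\
2p-d,&(p+1)/2\le d\le p,\\
d,&d\ge p.
\end{cases}
\end{equation}
We also bound the width of an arbitrary class above and below by linear functions of its dimension (Theorem~\ref{thm:linear}), and find the exact energy up to which the sublevel sets retract onto $\Rat_d$ (Theorem~\ref{thm:gap}). In Section~\ref{sec:hol} each map is made holomorphic by changing the $\db$-operator on the trivial bundle of rank two. A bound on the energy confines the operator to a ball. In Section~\ref{sec:strata} this ball is stratified by splitting type, and the strata turn out to be equivalent to sublevel sets in other degrees. This gives a recursion, from which we obtain vanishing results in Section~\ref{sec:vanishing} and the widths in Section~\ref{sec:widths}. A finite-dimensional calculation needed along the way is postponed to Section~\ref{sec:coprime}.

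The widths above the minimum are not critical values, since every harmonic map $S^2\to S^2$ minimises the energy in its degree \cite{ew}. They are instead associated with bubbling. The obvious way to represent $y_{p,d}$ for $d<p$ is to take a family of rational maps of degree $p$ and attach $p-d$ antiholomorphic bubbles, at a cost of $4\pi(2p-d)$. According to (\ref{eq:main}), this is optimal only for $d\ge(p+1)/2$. In degree zero it uses more than twice the energy required.

The widths make up the homology spectrum of $E$ in the sense of Gromov, who has posed the general problem of determining such spectra \cite{gromov}. For maps of the two-sphere, the bottom of the spectrum is well understood. Segal \cite{segal} showed that the rational maps carry all the homology in a range of dimensions which grows with $d$. Cohen, Cohen, Mann and Milgram \cite{ccmm} determined, for based maps, exactly which classes they carry. Maps of nearly minimal energy have been studied by Topping \cite{topping} and Rupflin \cite{rupflin}, and the first energy gap for $\alpha$-harmonic maps of degree $0$ and $\pm1$ by Lamm, Malchiodi and Micallef \cite{lmm}. We know of no earlier determination of widths arbitrarily far above the minimum. For connections on $S^4$, Dayaprema and Waldron \cite{dw} used the Yang--Mills flow to retract the first sublevel set onto the instantons. Theorem~\ref{thm:gap} is the corresponding statement for maps, where the gradient flow can become singular in finite time.

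The stratification we use is that of Atiyah and Bott \cite{ab}. Its relation to spaces of holomorphic maps was exploited by Kirwan \cite{kirwan}. The device of computing one stratum from the others inside a contractible space of complex structures appears in the work of Abreu and McDuff on symplectomorphism groups \cite{am}. Here it is combined with control of the energy.

We remark that maps are taken to be of Sobolev class $H^s$, for a fixed $s\ge3$, so that $\Map_d$ is a Hilbert manifold. Compact families can be smoothed with arbitrarily small change of energy, so the widths are the same for smooth maps.

\section{Holomorphic structures}\label{sec:hol}

We identify $S^2$ with $\C P^1=\C\cup\{\infty\}$. A map $u\in\Map_d$ is then a line subbundle $\ell_u\subset S^2\times\C^2$ of degree $-d$. Let $\Pi$ be the orthogonal projection onto $\ell_u$, and let $\Pi^\perp=1-\Pi$.

Let $\A$ be the Hilbert space of $(0,1)$-forms of class $H^{s-1}$ with values in the traceless $2\times2$ matrices. For $\beta=\xi\,d\bar z\in\A$ we use the auxiliary norm
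\[
\|\beta\|^2=\frac1\pi\int_\C \operatorname{tr}(\xi^*\xi)\,dx\,dy .
\]
To a map $u$ we associate the form
\[
\beta_u=\Pi^\perp(\db\Pi)\Pi\in\A .
\]
In a stereographic coordinate on the target, the integrand for $\beta_u$ is $|u_{\bar z}|^2/(1+|u|^2)^2$. The energy and the degree are given by
\[
E(u)=4\int_\C\frac{|u_z|^2+|u_{\bar z}|^2}{(1+|u|^2)^2},\qquad
d=\frac1\pi\int_\C\frac{|u_z|^2-|u_{\bar z}|^2}{(1+|u|^2)^2}.
\]
Therefore, for $d$ of either sign,
\begin{equation}\label{eq:energy}
E(u)=4\pi\bigl(d+2\|\beta_u\|^2\bigr),\qquad
\|\beta_{\bar u}\|^2=\|\beta_u\|^2+d .
\end{equation}

Each $\beta\in\A$ defines a holomorphic structure $\db-\beta$ on $S^2\times\C^2$.

\begin{defn}
A map $u$ is $\beta$-holomorphic if $\ell_u$ is a holomorphic subbundle for $\db-\beta$, that is, if $\Pi^\perp\beta\Pi=\beta_u$. The space of pairs $(\beta,u)$ with $u\in\Map_d$ a $\beta$-holomorphic map is denoted $Z(d)$.
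\end{defn}

The condition prescribes one entry of $\beta$ in a unitary frame adapted to $\ell_u$, and leaves the others free. Thus $Z(d)$ is a smooth bundle of affine Hilbert spaces over $\Map_d$, with section $u\mapsto(\beta_u,u)$. On $Z(d)$ we have
\begin{equation}\label{eq:pyth}
\|\beta\|^2=\|\beta_u\|^2+\|\beta-\beta_u\|^2 .
\end{equation}

Fix a number $\delta\in(0,1]$, which we omit from the notation. Everything below holds for each choice of $\delta$. For an integer $j\ge0$, let
\begin{align*}
B_j&=\{\beta\in\A:\ \|\beta\|^2<j+\delta\},\\
M(d,j)&=\{u\in\Map_d:\ E(u)<4\pi(d+2j+2\delta)\},\\
Z(d,j)&=\{(\beta,u)\in Z(d):\ \beta\in B_j\}.
\end{align*}
The set $B_j$ is open and convex. By (\ref{eq:energy}), $u\in M(d,j)$ if and only if $\beta_u\in B_j$.

\begin{prop}\label{prop:equiv}
The projection $(Z(d),Z(d,j))\to(\Map_d,M(d,j))$ is a homotopy equivalence of pairs.
\end{prop}
\begin{proof}
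By (\ref{eq:pyth}), the projection maps $Z(d,j)$ into $M(d,j)$. The deformation $(\beta_u+t(\beta-\beta_u),u)$, $0\le t\le1$, retracts $Z(d)$ onto the section. Again by (\ref{eq:pyth}), it preserves $Z(d,j)$.
\end{proof}

\section{Strata}\label{sec:strata}

By the Birkhoff--Grothendieck theorem, the bundle defined by $\beta$ is isomorphic to $\Oo(-k)\oplus\Oo(k)$ for a unique $k\ge0$. Let $\A_k$ be the set of such $\beta$, and let $\A_{\le k}=\A_0\cup\dots\cup\A_k$. We use the following facts from \cite[Sections 7, 14, 15]{ab}. The set $\A_{\le k}$ is open. For $k\ge1$, $\A_k$ is a closed complex submanifold of $\A_{\le k}$, of complex codimension $\dim H^1(\Oo(-2k))=2k-1$. It is a single orbit of the group $\G$ of $H^s$-maps $S^2\to SL_2(\C)$, and the orbit map has local sections. The stabiliser is the group of automorphisms of $\Oo(-k)\oplus\Oo(k)$ of determinant one, which is connected.

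In particular, for $\beta\in\A_0$ there is a unique $G_\beta\in\G$ with
\[
\db G_\beta=\beta G_\beta,\qquad G_\beta(\infty)=1 .
\]
The map $\beta\mapsto G_\beta$ is a homeomorphism of $\A_0$ onto the group $\G_0\simeq\Omega^2S^3$ of based maps. The $\beta$-holomorphic maps of degree $d\ge0$ are the maps $G_\beta R$ with $R\in\Rat_d$.

The other strata are described by the next result, which is the source of the recursion.

\begin{prop}\label{prop:strata}
If $k>j$, then $\A_k\cap B_j$ is empty. If $1\le k\le j$, there is a homotopy equivalence of pairs
\[
(\A_k,\A_k\cap B_j)\simeq(\Map_k,M(k,j-k)).
\]
\end{prop}
\begin{proof}
For $k\ge1$, the bundle $\Oo(-k')\oplus\Oo(k')$ has a holomorphic line subbundle of degree $k$ only if $k'=k$, and then it has just one. Hence $Z(-k)\to\A_k$ is a bijection. It is a homeomorphism because the orbit map has local sections. By Proposition~\ref{prop:equiv}, the pair in question is equivalent to $(\Map_{-k},M(-k,j))$. By (\ref{eq:energy}), $\|\beta_u\|^2=k+\|\beta_{\bar u}\|^2$ on $\Map_{-k}$. So $M(-k,j)$ is empty for $k>j$, and otherwise $u\mapsto\bar u$ identifies it with $M(k,j-k)$.
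\end{proof}

When $j$ is understood we write $V_k=\A_{\le k}\cap B_j$, so that $V_k=B_j$ for $k\ge j$. For $1\le k\le j$, the Thom isomorphism gives
\begin{equation}\label{eq:thom}
\begin{aligned}
H^i(\A_{\le k},\A_{\le k-1})&\cong H^{i-4k+2}(\Map_k),\\
H^i(V_k,V_{k-1})&\cong H^{i-4k+2}(M(k,j-k)).
\end{aligned}
\end{equation}
These are compatible with restriction, and there are similar isomorphisms in homology. The first does not involve $j$, and so holds for all $k\ge1$.

Next we consider the projection $q:Z(d)\to\A$ for $d\ge0$.

\begin{defn}
For $0\le k\le d$, $R_{d,k}$ is the space of pairs $(A,B)$ of binary forms of degrees $d-k$ and $d+k$ with no common zero on $\C P^1$, taken up to a common scalar factor.
\end{defn}

Thus $R_{d,0}=\Rat_d$, and $R_{0,0}=S^2$. For $d\ge1$, $R_{d,d}$ is an affine space, and each $R_{d,k}$ is the complement of a hypersurface in $\C P^{2d+1}$. By the Andreotti--Frankel theorem it has no homology above dimension $2d+1$.

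\begin{prop}\label{prop:fibres}
Let $d\ge0$. Then $q$ is a submersion with image $\A_{\le d}$. Over $\A_k$, $k\le d$, it is a fibre bundle with fibre $R_{d,k}$ and connected structure group.
\end{prop}
\begin{proof}
To lift a tangent vector of $\A$ at $(\beta,u)$, one has to solve an inhomogeneous $\db$-equation in the holomorphic line bundle $\operatorname{Hom}(\ell_u,\C^2/\ell_u)$. This bundle has degree $2d\ge0$, so the equation is always solvable. The holomorphic subbundles of degree $-d$ in $\Oo(-k)\oplus\Oo(k)$ are given by nowhere vanishing sections of $\Oo(d-k)\oplus\Oo(d+k)$, up to scalars. They form $R_{d,k}$ if $k\le d$, and there are none if $k>d$. Local trivialisations are provided by the action of $\G$.
\end{proof}

It follows that the strata $q^{-1}(\A_k)$ have the same codimensions as the $\A_k$, and that their Thom classes are pulled back from $\A$.

\section{Vanishing}\label{sec:vanishing}

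We begin with bounds which hold for all coefficients.

\begin{prop}\label{prop:general}
Let $d,j\ge0$. With coefficients in any field,
\begin{align}
H_i(M(d,j))&=0\quad\text{for } i>6j+2d+2,\label{eq:dim}\\
H_i(\Map_d,M(d,j))&=0\quad\text{for } i\le j.\label{eq:conn}
\end{align}
\end{prop}
\begin{proof}
We use induction on $j$, for all $d$ at once. Since $B_j$ is contractible, $\tilde H_i(V_0)\cong H_{i+1}(B_j,V_0)$. By (\ref{eq:thom}) and the inductive hypothesis, the $k$th stratum contributes to this group only if
\[
i\le 4k-3+6(j-k)+2k+2=6j-1 .
\]
So $V_0$ has no homology above dimension $6j$, and $q^{-1}(V_0)\cong V_0\times\Rat_d$ has none above $6j+2d+2$. By Proposition~\ref{prop:fibres} and the Serre spectral sequence, a stratum of $Z(d,j)$ with $k\ge1$ contributes only in dimensions up to
\[
(4k-2)+(2d+1)+6(j-k)+2k+2=6j+2d+1 .
\]
With Proposition~\ref{prop:equiv}, this proves (\ref{eq:dim}).

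For $k\ge1$, the pair $(\A_k,\A_k\cap B_j)$ has no homology in dimensions $\le j-k$. This is the inductive hypothesis if $k\le j$, and is vacuous otherwise. In the exact sequence
\[
H_{i-4k+3}(\A_k,\A_k\cap B_j)\to H_i(\A_{\le k-1},V_{k-1})\to H_i(\A_{\le k},V_k),
\]
the first group therefore vanishes for $i\le j$. For such $i$, $H_i(\A_0,V_0)$ injects into the direct limit $H_i(\A,B_j)=0$. Now filter the pair $(Z(d),Z(d,j))$ by its strata. By the Serre spectral sequence, the open stratum contributes nothing in dimensions $\le j$. The $k$th stratum contributes nothing in dimensions $\le(4k-2)+(j-k)$, and this number exceeds $j$. This proves (\ref{eq:conn}).
\end{proof}

For the rest of this section, $p$ is an odd prime and coefficients are in $\F_p$. The Pontryagin ring of $\G_0\simeq\Omega^2S^3$ is \cite{clm}
\begin{equation}\label{eq:ring}
H_*(\G_0)=\Lambda[x_0,x_1,\dots]\otimes\F_p[y_1,y_2,\dots],\quad
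\dim x_i=2p^i-1,\quad \dim y_i=2p^i-2 .
\end{equation}
Below dimension $2p-2$ it is spanned by $1$ and $x_0$.

Let $\Omega_d\subset\Map_d$ be the space of based maps, and choose $u_0\in\Omega_d$. Up to homotopy, $Gu_0$ is the loop sum of $u_0$ with the image of $G$ under the Hopf map. Hence $G\mapsto Gu_0$ is a homotopy equivalence $\G_0\to\Omega_d$.

\begin{defn}
The class $y_{p,d}\in H_{2p-2}(\Map_d)$ is the image of $y_1$ under $G\mapsto Gu_0$.
\end{defn}

\begin{lem}\label{lem:map}
The images of $y_1^n$ in $H_*(\Map_d)$ are nonzero for all $n$. If $0<d<p$, then below dimension $2p-2$ the homology of $\Map_d$ is that of $S^3$.
\end{lem}
\begin{proof}
Consider the Wang sequence of the evaluation fibration $\Omega_d\to\Map_d\to S^2$,
\[
H_{i-1}(\Omega_d)\to H_i(\Omega_d)\to H_i(\Map_d)\to H_{i-2}(\Omega_d)\to H_{i-1}(\Omega_d).
\]
The group $\G_0$ acts fibrewise, so the first map is linear over $H_*(\G_0)$, up to sign. It is therefore multiplication by a scalar multiple of $x_0$. By (\ref{eq:ring}), its image does not contain $y_1^n$. Since $\pi_1(\Map_d)\cong\mathbb{Z}/2d$ \cite{hu}, the scalar is nonzero for $0<d<p$. The second statement now follows from the sequence.
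\end{proof}

The following is proved in Section~\ref{sec:coprime}.

\begin{prop}\label{prop:coprime}
Let $0\le k<d$ and $d+k<p$. Then $R_{d,k}$ has the mod $p$ cohomology of $S^3$. If $R_{d,k}$ is regarded as a fibre of $q$, the restriction $H^3(\Map_d)\to H^3(R_{d,k})$ is an isomorphism.
\end{prop}

It leads to a sharper form of (\ref{eq:dim}). Both the top dimension and the gap beneath it will be needed.

\begin{prop}\label{prop:gap}
\textup{(a)} If $j<p$ and $m\ge0$, then $H^i(V_m)=0$ unless $i\le4j-3$ or $i=4j$.

\textup{(b)} If $d\ge1$ and $d+j<p$, then $H^i(M(d,j))=0$ unless $i\le4j$ or $i=4j+3$.
\end{prop}
\begin{proof}
We prove both by induction on $j$. In (a), the value $i=0$ is among those allowed. We have $\tilde H^i(V_m)\cong H^{i+1}(B_j,V_m)$. By (\ref{eq:thom}), this vanishes unless
\[
H^{i-4k+3}(M(k,j-k))\ne0\quad\text{for some } k \text{ with } m<k\le j .
\]
Since $k+(j-k)<p$, statement (b) for $j-k$ applies. It gives $i\le4j-3$ or $i=4j$.

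For (b), write $Z=Z(d,j)$ and $Z'=q^{-1}(V_{d-1})$. Let $\zeta\in H^3(Z)$ be the pull-back of a generator of $H^3(\Map_d)$. For $m\le d-1$ consider the map
\begin{equation}\label{eq:lh}
H^i(V_m)\oplus H^{i-3}(V_m)\to H^i(q^{-1}V_m),\qquad
(a,a')\mapsto q^*a+q^*a'\cup\zeta .
\end{equation}
The nonempty strata of $V_m$ have $k\le j$, so that $d+k<p$. By Proposition~\ref{prop:coprime} and the Leray--Hirsch theorem, the analogue of (\ref{eq:lh}) over each of these strata is an isomorphism. The maps commute with the Thom isomorphisms and with the exact sequences of the pairs $(V_m,V_{m-1})$. By the five lemma and induction on $m$, (\ref{eq:lh}) is an isomorphism. By (a), then, $H^i(Z')=0$ unless $i\le4j$ or $i=4j+3$.

If $d>j$, then $Z=Z'$. If $d\le j$, then $Z$ lies over $V_d$, and the fibres over the last stratum are contractible. Hence
\[
q^*:H^i(V_d,V_{d-1})\to H^i(Z,Z')
\]
is an isomorphism. A class on $Z$ which vanishes on $Z'$ is therefore pulled back from $V_d$. By (a), it is zero if $i>4j$. So $H^i(Z)$ injects into $H^i(Z')$ for $i>4j$, and (b) follows from Proposition~\ref{prop:equiv}.
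\end{proof}

\section{Widths}\label{sec:widths}

We first show that $y_1$ is carried by a ball of squared radius arbitrarily close to $(p-1)/2$.

\begin{prop}\label{prop:carried}
Let $p$ be an odd prime and let $j=(p-1)/2$. For every $\delta\in(0,1]$, the class $y_1\in H_{4j}(\A_0;\F_p)$ is carried by $V_0=\A_0\cap B_j$.
\end{prop}
\begin{proof}
By (\ref{eq:ring}), $H^{4j}(\A_0)$ is one-dimensional. Let $\eta$ be a generator. We have to show that $\eta$ does not vanish on $V_0$. We extend it across the strata with $k<j$, detect the extension on the stratum $k=j$, and then return to $V_0$.

For $1\le k<j$ we have $3<4(j-k)+3<2p-2$. By (\ref{eq:thom}) and Lemma~\ref{lem:map},
\[
H^{4j+1}(\A_{\le k},\A_{\le k-1})\cong H^{4(j-k)+3}(\Map_k)=0 .
\]
So $\eta$ extends to a nonzero class $\eta'\in H^{4j}(\A_{\le j-1})$.

The strata with $k>j$ have real codimension at least $4j+2$. Hence $H^{4j+1}(\A,\A_{\le j})=0$, and, as $\A$ is contractible, $H^{4j}(\A_{\le j})=0$. The coboundary of $\eta'$ is therefore a nonzero element of
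\[
H^{4j+1}(\A_{\le j},\A_{\le j-1})\cong H^3(\Map_j).
\]
By Proposition~\ref{prop:coprime}, this element is nonzero on $\Rat_j\subset M(j,0)$. So its restriction to
\[
H^{4j+1}(V_j,V_{j-1})\cong H^3(M(j,0))
\]
is nonzero. This restriction is the coboundary of $\eta'|_{V_{j-1}}$, which is therefore nonzero.

Finally, for $1\le k<j$, Proposition~\ref{prop:gap}(b) gives
\[
H^{4j}(V_k,V_{k-1})\cong H^{4(j-k)+2}(M(k,j-k))=0 .
\]
Thus $H^{4j}(V_{j-1})\to H^{4j}(V_0)$ is injective, and $\eta|_{V_0}\ne0$.
\end{proof}

We can now prove (\ref{eq:main}), which may be written as follows.

\begin{thm}\label{thm:main}
For every odd prime $p$ and every $d\ge0$,
\[
w(y_{p,d})=4\pi d+8\pi\min\Bigl\{\frac{p-1}{2},\ \max(p-d,0)\Bigr\}.
\]
\end{thm}
\begin{proof}
Let $b=(p-1)/2$, so that $y_{p,d}$ has dimension $4b$. It is nonzero by Lemma~\ref{lem:map}.

The lower bound is trivial for $d\ge p$. For $d<p$, take $\delta=1$ and $j=\min(b,p-d)-1$. Then $d+j<p$ and $4j+3<4b$. If $d\ge1$, Proposition~\ref{prop:gap}(b) gives $H_{4b}(M(d,j))=0$. If $d=0$, the same follows from part (a), because $M(0,j)\simeq V_0\times S^2$. Hence $w(y_{p,d})\ge4\pi d+8\pi(j+1)$, as required.

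For the first upper bound, take $j=b$ and fix a based rational map $R$ of degree $d$. By (\ref{eq:energy}) and (\ref{eq:pyth}), the map $\beta\mapsto G_\beta R$ sends $V_0$ into $M(d,b)$. By Proposition~\ref{prop:carried}, $M(d,b)$ carries $y_{p,d}$. Letting $\delta\to0$, we obtain $w(y_{p,d})\le4\pi d+8\pi b$.

For the second upper bound, assign the weight $p^i$ to $x_i$ and $y_i$, and let weights add under multiplication. By \cite{ccmm}, the based rational maps of degree $d$ carry the subspace of $H_*(\Omega_d)$ spanned by the monomials of weight at most $d$. In particular they carry $y_1$ when $d\ge p$, which settles that case. If $d<p$, take a compact family of based rational maps of degree $p$ which carries $y_1$. Make these maps constant on a disk of radius $\epsilon$ about the base point, by a radial reparameterisation of the disk of radius $2\epsilon$. This changes their energies by $O(\epsilon^2)$, uniformly. In the small disk insert a conformally rescaled antiholomorphic map of degree $d-p$, modified in the same way. The result is the loop sum of the family with a fixed map, so it carries $y_{p,d}$. Its energies are at most $4\pi(2p-d)+O(\epsilon^2)$.
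\end{proof}

For arbitrary classes we have the following.

\begin{thm}\label{thm:linear}
Let $d\ge0$, and let $\alpha\in H_n(\Map_d)$ be a nonzero class with coefficients in any field. Then
\[
\frac{4\pi}{3}\,(n+d-2)\le w(\alpha)\le4\pi(d+2n).
\]
\end{thm}
\begin{proof}
By (\ref{eq:conn}), $M(d,n)$ carries $\alpha$ for every $\delta$. This gives the upper bound. Let $j$ be the integer part of $(w(\alpha)-4\pi d)/8\pi$. For $\delta=1$, $M(d,j)$ carries $\alpha$. By (\ref{eq:dim}),
\[
n\le6j+2d+2\le\frac{3w(\alpha)}{4\pi}-d+2 . \qedhere
\]
\end{proof}

The first sublevel set can be described completely.

\begin{thm}\label{thm:gap}
Let $d\ge0$. There is a strong deformation retraction $u\mapsto u_t$ of $\{u\in\Map_d:E(u)<4\pi(d+2)\}$ onto $\Rat_d$, with $u_1=u$ and
\[
E(u_t)-4\pi d\le t^2\bigl(E(u)-4\pi d\bigr),\qquad0\le t\le1 .
\]
For $c>4\pi(d+2)$, the inclusion $\Rat_d\subset\{E<c\}$ is not a homology equivalence.
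\end{thm}
\begin{proof}
If $E(u)<4\pi(d+2)$, then $\|\beta_u\|<1$. By Proposition~\ref{prop:strata}, $t\beta_u\in\A_0$ for $0\le t\le1$. Let
\[
u_t=G_{t\beta_u}\,G_{\beta_u}^{-1}\,u .
\]
This depends continuously on $(u,t)$. It is $t\beta_u$-holomorphic, so the energy bound follows from (\ref{eq:energy}) and (\ref{eq:pyth}). The map $u_0$ is rational. If $u$ is rational, then $\beta_u=0$ and $u_t=u$.

Now let $c>4\pi(d+2)$. Take $p=3$, $j=1$, and $\delta$ so small that $M(d,1)\subset\{E<c\}$. Let $I\subset H_*(\Map_d;\F_3)$ be the subspace carried by $\Rat_d$. The map $(\beta,R)\mapsto G_\beta R$ sends $V_0\times\Rat_d$ into $M(d,1)$. By Proposition~\ref{prop:carried}, $\{E<c\}$ therefore carries $y_1\cdot I$. If the inclusion were a homology equivalence, we would have $y_1\cdot I\subset I$. Then $I$ would contain the image of every $y_1^n$. This contradicts Lemma~\ref{lem:map}, since $\Rat_d$ is finite-dimensional.
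\end{proof}

\section{Coprime polynomials}\label{sec:coprime}

It remains to prove Proposition~\ref{prop:coprime}. Coefficients are in $\F_p$. For $1\le m\le n$, let $Y(m,n)$ be the manifold of pairs $(A,B)$ of coprime polynomials in which $B$ is monic of degree $n$ and $\deg A<m$. Define $r:Y(m,n)\to\C^*$ by
\[
r(A,B)=\prod_{B(z)=0}A(z),
\]
the roots being counted with multiplicity.

\begin{lem}\label{lem:Y}
If $n<p$, then $r$ induces an isomorphism in mod $p$ homology.
\end{lem}
\begin{proof}
We use induction on $m$. For $m=1$, $Y(1,n)=\C^*\times\C^n$ and $r=A^n$, so the claim is clear.

Let $m<n$. On $Y(m+1,n)$, let $a$ be the coefficient of $z^m$ in $A$. The smooth hypersurface $a=0$ is $Y(m,n)$. On its complement $U$, write $A=aA_0$ and $B=A_0C+B_0$ with $\deg B_0<m$. Then
\[
U\cong\C^*\times\C^{n-m}\times Y(m,m),\qquad r(B_0,A_0)=\pm\, r(A,B)/a^n .
\]
By induction, $(a,r):U\to\C^*\times\C^*$ is a homology isomorphism.

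Consider the tube maps $H_{i-1}(Y(m,n))\to H_i(U)$ in the Gysin sequence. A point goes to a meridian, on which $(a,r)$ has winding numbers $(1,0)$. By induction, $H_1(Y(m,n))$ is generated by an orbit of the action $A\mapsto e^{i\theta}A$. This class goes to the torus swept out by a meridian under the action. An orbit in $U$ has winding numbers $(1,n)$, so the torus has degree $\pm n\ne0$ mod $p$. The tube maps are therefore injective, and their cokernel is the homology of $Y(m+1,n)$. It has rank one in dimensions $0$ and $1$, vanishes otherwise, and is detected by $r$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:coprime}]
Let $m=d-k$ and $n=d+k$, so that $1\le m\le n<p$. Regard $A$ and $B$ as polynomials in $z$, and let $a$ be the coefficient of $z^m$ in $A$. On the hypersurface $a=0$ of $R_{d,k}$ we can take $B$ to be monic, so the hypersurface is $Y(m,n)$. On its complement we can take $A$ to be monic. Division of $B$ by $A$ then identifies the complement with $\C^{n-m+1}\times Y(m,m)$. By Lemma~\ref{lem:Y}, both pieces have the homology of a circle.

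The first homology of the complement is detected by the function $\operatorname{Res}(A,B)/a^{m+n}$, where $\operatorname{Res}$ is the resultant of the binary forms. This function has a pole of order $m+n=2d$ along the hypersurface. As $p\nmid2d$, a meridian generates the first homology of the complement. The Gysin sequence now shows that $R_{d,k}$ has the homology of $S^3$.

By Lemma~\ref{lem:map}, it remains to find a map $S^3\to R_{d,k}$ which is nonzero in $H_3(\Map_d)$. Let the fibre lie over $\beta\in\A_k$, and fix an isomorphism $\phi$ from $\Oo(-k)\oplus\Oo(k)$ to the bundle defined by $\beta$. For $\gamma\in SU(2)=S^3$, let $\lambda_1$ and $\lambda_2$ be the linear forms on $\C^2$ given by the rows of $\gamma$. Then $(\lambda_1^m,\lambda_2^n)$ defines a point of $R_{d,k}$. The resulting family in $\Map_d$ lifts to the family
\[
\psi_\gamma=\phi(\lambda_1^m,\lambda_2^n)
\]
in the space $\Psi$ of nowhere vanishing $H^s$-sections of $\Oo(d)\otimes\C^2$. The value of $\psi_\gamma$ at $[1:0]$ is the image of $(\gamma_{11}^m,\gamma_{21}^n)$ under a fixed invertible matrix. This defines a map $S^3\to\C^2\setminus\{0\}$ of degree $\pm mn\ne0$ mod $p$. So the family is nonzero in $H_3(\Psi)$.

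The projection $\Psi\to\Map_d$ is a principal bundle whose group, the space of maps $S^2\to\C^*$, retracts onto $S^1$. By Lemma~\ref{lem:map}, $H_2(\Map_d)=0$. The Gysin sequence of this bundle therefore shows that $H_3(\Psi)\to H_3(\Map_d)$ is injective, which completes the proof.
\end{proof}

\section{Concluding remarks}

We have not determined the whole spectrum. For the classes at the prime $2$, and for most of the higher monomials in (\ref{eq:ring}), Theorem~\ref{thm:linear} gives only the order of growth.

Up to a unit, $y_{p,d}$ is the Hurewicz image of an element of order $p$ in $\pi_{2p}(S^2)=\pi_{2p-2}(\Omega_d)$. So (\ref{eq:main}) is also a lower bound for families parameterised by $S^{2p-2}$ which represent this element. Proposition~\ref{prop:carried} supplies a cycle rather than a sphere, and we do not know whether spherical families always achieve the same value.

\begin{thebibliography}{99}

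\bibitem{am} M.~Abreu and D.~McDuff, Topology of symplectomorphism groups of rational ruled surfaces, {\it J. Amer. Math. Soc.} {\bf 13} (2000), 971--1009.

\bibitem{ab} M.~F.~Atiyah and R.~Bott, The Yang--Mills equations over Riemann surfaces, {\it Phil. Trans. R. Soc. Lond. A} {\bf 308} (1983), 523--615.

\bibitem{ccmm} F.~R.~Cohen, R.~L.~Cohen, B.~M.~Mann and R.~J.~Milgram, The topology of rational functions and divisors of surfaces, {\it Acta Math.} {\bf 166} (1991), 163--221.

\bibitem{clm} F.~R.~Cohen, T.~J.~Lada and J.~P.~May, {\it The Homology of Iterated Loop Spaces}, Lecture Notes in Mathematics 533, Springer, 1976.

\bibitem{dw} A.~Dayaprema and A.~Waldron, Parabolic gap theorems for the Yang--Mills energy, arXiv:2412.21050.

\bibitem{ew} J.~Eells and J.~C.~Wood, Restrictions on harmonic maps of surfaces, {\it Topology} {\bf 15} (1976), 263--266.

\bibitem{gromov} M.~Gromov, Morse spectra, homology measures and parametric packing problems, arXiv:1710.03616.

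\bibitem{hu} S.-T.~Hu, Concerning the homotopy groups of the components of the mapping space $Y^{S^p}$, {\it Indag. Math.} {\bf 8} (1946), 623--629.

\bibitem{kirwan} F.~Kirwan, On spaces of maps from Riemann surfaces to Grassmannians and applications to the cohomology of moduli of vector bundles, {\it Ark. Mat.} {\bf 24} (1986), 221--275.

\bibitem{lmm} T.~Lamm, A.~Malchiodi and M.~Micallef, A gap theorem for $\alpha$-harmonic maps between two-spheres, arXiv:1903.10217.

\bibitem{rupflin} M.~Rupflin, Sharp quantitative rigidity results for maps from $S^2$ to $S^2$ of general degree, arXiv:2305.17045.

\bibitem{segal} G.~Segal, The topology of spaces of rational functions, {\it Acta Math.} {\bf 143} (1979), 39--72.

\bibitem{topping} P.~M.~Topping, A rigidity estimate for maps from $S^2$ to $S^2$ via the harmonic map flow, arXiv:2009.10459.

\end{thebibliography}

\end{document}
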